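\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\def\Bir{\mathrm{Bir}}
\def\PGL{\mathrm{PGL}}
\def\Exc{\mathrm{Exc}}
\def\OO{\mathcal{O}}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\GG{\mathbb{G}}
\def\II{\mathscr{I}}
\def\Sf{\mathscr{S}}
\def\cf{\mathfrak{c}}
\def\dto{\dashrightarrow}
\newcommand{\df}[1]{\textbf{\textit{#1}}}

\begin{document}
\title{Nodal curves and generators of the Cremona group of $\PP_3(\CC)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
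We prove that the Cremona group of the complex projective space of dimension $3$ is generated by the transformations that blow up the components of one nodal curve and blow down onto the components of another. These transformations are dense in the group. We also prove that every rational threefold is dominated by such a blow up of $\PP_3$, and by three successive blow ups of $\PP_3$ with smooth centres. In any dimension, every Cremona transformation is a quotient of two whose linear systems are defined only by multiplicities along subvarieties of codimension $2$.

\medskip
\noindent\emph{$2020$ Mathematics Subject Classification. --- $14E05$, $14E07$.}
\end{abstract}
\maketitle

\section{Introduction}

Let $\Bir(\PP_n)$ be the group of birational transformations of the complex projective space of dimension $n$. A \df{nodal curve} in a smooth projective threefold $V$ will be a union $\Gamma=C_1\cup\dots\cup C_r$ of smooth irreducible curves, taken in a given order, whose only singularities are points where two components meet with distinct tangents. It may be disconnected or empty. Denote by $V(\Gamma)$ the threefold obtained by blowing up $C_1$, then the strict transform of $C_2$, and so on. A birational map $V\dto V'$ is \df{nodal} if it lifts to an isomorphism
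\[
V(\Gamma)\simeq V'(\Gamma')
\]
for some nodal curves $\Gamma$ and $\Gamma'$. A nodal element of $\Bir(\PP_3)$ has no isolated base point and no infinitely near base curve. It is given by all the surfaces of some degree with assigned multiplicities along the $C_i$, and so is its inverse along the components of $\Gamma'$.

The first example is the cubo-cubic transformation, for which $\Gamma$ and $\Gamma'$ are smooth sextics of genus $3$. No other transformation has a smooth irreducible curve as its base scheme (\cite{Katz}). D\'eserti and Han constructed in \cite{DH} a family of bidegree $(4,4)$ of the same shape. There $\Gamma$ is the union of a trigonal curve of degree $8$ and genus $5$ with its $5$-secant line, and the base scheme is again arithmetically Cohen--Macaulay (ACM). Such examples look exceptional, since the base locus of a Cremona transformation can be arbitrarily singular. Our purpose is to show that maps of this shape account for the whole group.

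In the plane, the theorem of Noether and Castelnuovo shows that infinitely near base points are not needed to generate the group. From dimension $3$ on, the main results about generators are negative. Transformations of bounded degree do not generate $\Bir(\PP_n)$ (\cite{Hudson}, \cite{Pan}), and neither do the linear and de Jonqui\`eres ones (\cite{BLZ}). We obtain the following positive statement.

\begin{theoalph}\label{thm:gen}
The group $\Bir(\PP_3)$ is generated by the nodal transformations. Moreover
\begin{itemize}
\item the nodal transformations are dense in $\Bir(\PP_3)$ for the Zariski topology;
\item those whose base scheme is ACM already generate $\Bir(\PP_3)$.
\end{itemize}
\end{theoalph}

The number of blow ups needed to resolve a rational map from $\PP_3$ is unbounded. The next result says that a Cremona transformation of the source always brings it down to three.

\begin{theoalph}\label{thm:dom}
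For every projective rational threefold $X$ there are a nodal curve $\Gamma\subset\PP_3$ and a birational morphism $\PP_3(\Gamma)\to X$. Moreover
\begin{itemize}
\item $X$ is birationally dominated by three successive blow ups of $\PP_3$ along smooth, possibly disconnected, centres;
\item for some $X$ one such blow up is not enough, so $\Gamma$ cannot always be taken smooth.
\end{itemize}
\end{theoalph}

In higher dimension we prove less: we control the contracted divisors, but not the singularities of the base locus.

\begin{theoalph}\label{thm:high}
Let $X$ be a normal projective rational variety of dimension $n\geq2$. There is a birational map $\PP_n\dto X$ under which every complete base point free linear system on $X$ becomes the system of all hypersurfaces of some degree with assigned multiplicities along finitely many subvarieties of codimension $2$. In particular every element of $\Bir(\PP_n)$ can be written $\alpha\circ\beta^{-1}$, where $\alpha$ and $\beta$ are given by linear systems of this kind.
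\end{theoalph}

The main step towards Theorems~\ref{thm:gen} and~\ref{thm:dom} is a moving lemma (Corollary~\ref{cor:mobile}). It says that any iterated blow up of $\PP_3$ has a nodal map to $\PP_3$ in general position with respect to given curves and surfaces. For Theorem~\ref{thm:gen}, and only there, we combine it with the strong factorization theorem for threefolds, proved in the recent preprint \cite{Oda} on the basis of \cite{Cut}.

The idea of turning an exceptional divisor into a hypersurface by a Cremona transformation goes back to Noether's resolution of plane curves. Its local form, a general projection followed by $z\mapsto z/f$, is Gromov's proof that blow ups preserve uniform rationality (\cite{Gromov}, \emph{see} \cite[\S 2]{BB}). The closest earlier global work that we know is the memoir of Chisini (\cite{Chisini}, \emph{see} \cite[Chap.~I]{Zariski}), which reduces the singularities of a surface to ordinary multiple curves by Cremona transformations. Theorem~\ref{thm:dom} is an analogue of his statement for linear systems, with an independent proof. Theorem~\ref{thm:gen} requires in addition the control of a map and of its inverse at the same time. We do not classify the curves $\Gamma$ that occur in it.

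\tableofcontents

\section{Definitions and first properties}

Until the end of \S\ref{sec:elem} threefolds are smooth and projective. We keep the same name for a subset and for its image or preimage when these are isomorphic. The exceptional locus of a birational morphism $\pi$ is $\Exc(\pi)$.

\subsection{Configurations and charts}

Let $\pi\colon V(\Gamma)\to V$ be as in the introduction. Near a point of $C_i\cap C_j$, with $i<j$, there are analytic coordinates such that $C_i=\{z=u=0\}$ and $C_j=\{z=v=0\}$. Then $V(\Gamma)$ is the closure of the graph of
\[
\Big(\frac zu,\frac z{uv}\Big)\colon V\dto\PP_1\times\PP_1 .
\]
The fibre over the node has two components. The one on which $z/u$ is not constant is the strict transform of a fibre of the blow up of $C_i$. We call it a \df{special curve} of $\pi$.

\begin{definition}
Let $Z$ be a threefold.
\begin{itemize}
\item Let $F\subset Z$ be closed of dimension at most $1$, and let $F^\circ$ be the locus where $F$ is a smooth curve. A \df{marking} of $F$ is a closed subset $\Theta$, of dimension at most $1$, of the $\PP_1$-bundle of normal directions to $F^\circ$. When no marking is mentioned it is empty.
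\item A \df{fibred surface} is an irreducible closed surface $S\subset Z$, with a smooth dense open subset $S^\circ$ and a smooth morphism from $S^\circ$ to a curve. The fibres of this morphism are the \df{fibres} of $S$.
\item The pair $(F,\Theta)$ is \df{transverse} to $S$ if $F$ meets $S$ only in $F^\circ\cap S^\circ$, transversally, at most once on each fibre, and if at each of these points the direction of the fibre is not in $\Theta$.
\end{itemize}
\end{definition}

Shrinking $S^\circ$ only makes transversality stronger. The exceptional divisors of $\pi\colon V(\Gamma)\to V$ are fibred surfaces, the open subset being the part over the smooth locus of $\Gamma$. If a nodal curve $\Lambda\subset V(\Gamma)$ is transverse to all of them, then $\pi$ embeds $\Lambda$, the curve $\Gamma\cup\Lambda$ is nodal, and $V(\Gamma)(\Lambda)=V(\Gamma\cup\Lambda)$.

\begin{definition}
A \df{configuration} in $Z$ is a triple $\cf=(F,\Theta,\Sf)$, where $(F,\Theta)$ is as above and $\Sf$ is a finite collection of fibred surfaces. The same surface may occur with several fibrations.
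\begin{itemize}
\item A nodal curve $\Lambda\subset Z$ is \df{admissible} for $\cf$ if it is disjoint from $F$ and transverse to each member of $\Sf$.
\item A \df{chart} of $Z$ is a nodal map $Z\dto\PP_3$, given with an isomorphism $Z(\Lambda)\simeq\PP_3(\Gamma)$.
\item The chart is \df{adapted} to $\cf$ if $\Lambda$ is admissible and $(F,\Theta)$ is transverse to the exceptional divisors of $\PP_3(\Gamma)\to\PP_3$.
\item The threefold $Z$ is \df{mobile} if every configuration in $Z$ has an adapted chart.
\end{itemize}
\end{definition}

The identity shows that $\PP_3$ is mobile. Configurations can be moved up and down a blow up, as follows.

\begin{nota}
Let $\Lambda$ be admissible for $\cf$. The configuration $\cf^\Lambda$ in $Z(\Lambda)$ has the same pair $(F,\Theta)$. Its fibred surfaces are the exceptional divisors over $\Lambda$ and the strict transforms of the members $S$ of $\Sf$, where the fibres meeting $\Lambda$ are removed from $S^\circ$.
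\end{nota}

\begin{lem}\label{lem:up}
If $\cf^\Lambda$ has an adapted chart, so has $\cf$.
\end{lem}

\begin{proof}
Let $\Lambda'$ be admissible for $\cf^\Lambda$. Then $\Lambda\cup\Lambda'$ is nodal and disjoint from $F$. Let $S\in\Sf$. The fibres of $Z(\Lambda)\to Z$ over $\Lambda\cap S$ lie in the strict transform of $S$, outside its chosen open subset, so $\Lambda'$ misses them. Elsewhere $\Lambda'$ is transverse to $S$ and misses the fibres met by $\Lambda$. Hence $\Lambda\cup\Lambda'$ is admissible for $\cf$.
\end{proof}

\begin{nota}\label{nota:down}
Let $\pi\colon Y=V(\Gamma)\to V$, and let $\cf=(F,\Theta,\Sf)$ be a configuration in $Y$. Define a configuration $\pi(\cf)=(G,\Xi,\Sf')$ in $V$ as follows.
\begin{itemize}
\item $G=\Gamma\cup\pi(F)$.
\item Over $G^\circ\setminus\Gamma$ the marking $\Xi$ is $\Theta$. Over $G^\circ\cap\Gamma$, where $\Exc(\pi)$ is the bundle of normal directions, it is $F\cap\Exc(\pi)$.
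\item $\Sf'$ consists of the images of the non exceptional members $S$ of $\Sf$, with open subset $S^\circ\setminus\Exc(\pi)$.
\end{itemize}
We will use three properties of $\cf$ with respect to $\pi$:
\begin{itemize}
\item[(P1)] $F$ misses the special curves of $\pi$;
\item[(P2)] $F\cap\Exc(\pi)$ is finite;
\item[(P3)] $(F,\Theta)$ is transverse to the exceptional divisors of $\pi$.
\end{itemize}
\end{nota}

\begin{lem}\label{lem:down}
Let $V(\Lambda)\simeq\PP_3(\Gamma_0)$ be a chart adapted to $\pi(\cf)$. Then $\Lambda\subset Y$ is admissible for $\cf$, and $Y(\Lambda)\simeq\PP_3(\Gamma_0\cup\Gamma)$. Each of the properties \textup{(P1)}, \textup{(P2)}, \textup{(P3)} that holds for $\pi$ also holds for $Y(\Lambda)\to\PP_3$. In particular, under \textup{(P3)} this chart of $Y$ is adapted to $\cf$.
\end{lem}

\begin{proof}
Write $\pi_0\colon\PP_3(\Gamma_0)\to\PP_3$. The first assertions hold because $\Lambda$ misses $G$ and $\Gamma$ is transverse to the exceptional divisors of $\pi_0$. Property (P2) is preserved because $G\cap\Exc(\pi_0)$ is finite.

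The curve $\Gamma_0\cup\Gamma$ has three kinds of nodes. The nodes of $\Gamma$ are outside $\Exc(\pi_0)$ and keep their special curves. The fibres of $\pi_0$ over the nodes of $\Gamma_0$ miss $G$. Finally, the special curve over a point of $\Gamma_0\cap\Gamma$ is the strict transform of a fibre of $\pi_0$. This fibre meets $G$ at a single point, which lies on $G^\circ\cap\Gamma$, with a direction outside $\Xi$. So its strict transform misses $F$, and (P1) is preserved.

Assume (P3). The points of $\pi(F\cap\Exc(\pi))$ are singular on $G$, hence outside $\Exc(\pi_0)$, and nothing changes there. At the points of $\pi(F)\cap\Exc(\pi_0)$ the required conditions are those satisfied by $(G,\Xi)$. Note that the fibres of $\pi_0$ through these points miss $\Gamma$.
\end{proof}

\begin{lem}\label{lem:two}
Let $\phi_1,\dots,\phi_m$ be charts of $Z$. There is a configuration in $Z$ such that, for every chart $\phi$ adapted to it, all the maps $\phi\circ\phi_i^{-1}$ are nodal.
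\end{lem}

\begin{proof}
Let $\phi_i$ be given by $Z(\Lambda_i)\simeq\PP_3(\Gamma_i)$. Take $F=\bigcup\Lambda_i$. Take for $\Sf$ the images in $Z$ of the exceptional divisors over $\Gamma_i$ that are not contracted into $\Lambda_i$, with their fibrations restricted to the complement of $\Lambda_i$. Let $Z(\Lambda)\simeq\PP_3(\Gamma)$ be adapted. Then $\Lambda$ and $\Lambda_i$ are disjoint, $\Lambda$ is transverse to the exceptional divisors over $\Gamma_i$, and $\Lambda_i$ to those over $\Gamma$. Hence
\[
\PP_3(\Gamma_i\cup\Lambda)\simeq Z(\Lambda_i\cup\Lambda)\simeq\PP_3(\Gamma\cup\Lambda_i).\qedhere
\]
\end{proof}

\subsection{General position in $\PP_3$}

We use Kleiman's theorem (\cite{Kleiman}) in the following form. Let $U_1$, $U_2$ be constructible subsets of an orbit $\Omega$ of $\PGL_4$. A general translate of $U_1$ meets $U_2$ in dimension at most $\dim U_1+\dim U_2-\dim\Omega$, and transversally if $U_1$ and $U_2$ are smooth.

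\begin{lem}\label{lem:kleiman}
A general translate of a marked set $(F,\Theta)\subset\PP_3$ is transverse to a given fibred surface $S$. Consequently, if $\phi\in\Bir(\PP_3)$ is nodal and $A\in\PGL_4$ is general, then $\phi\circ A$ is adapted to a given configuration in $\PP_3$.
\end{lem}

\begin{proof}
By transitivity on points, a general translate of $F$ meets $S$ only in $F^\circ\cap S^\circ$, and transversally. Pairs of distinct points form an orbit of dimension $6$. Those on $F$ have dimension at most $2$, and those on a fibre of $S$ have dimension $3$. So no fibre is met twice. Triples made of a point and two distinct tangent directions form an orbit of dimension $7$. Those whose first direction is tangent to $F^\circ$ and whose second is in $\Theta$ have dimension at most $2$. Those whose second direction is tangent to a fibre of $S$ have dimension $4$. So $\Theta$ is avoided.

For the last assertion, let $\phi$ be given by $\PP_3(\Lambda)\simeq\PP_3(\Gamma)$. A general translate of $\Lambda$ misses $F$. Apply the first assertion to $\Lambda$ and the members of $\Sf$, and then to $(F,\Theta)$ and the surfaces contracted by $\phi$.
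\end{proof}

The next statement is a form of the classical trisecant lemma.

\begin{lem}\label{lem:chords}
Let $(M,\Xi)$ be a marked set in $\PP_3$. Let $M_1$, $M_2$ be irreducible curves in $M$, possibly equal, neither of which lies in a plane. A general line joining $M_1$ to $M_2$ meets $M$ in exactly two points. The tangents at these points are not coplanar, and at both of them the direction of the line is outside $\Xi$.
\end{lem}

\begin{proof}
Let $x\in M_1$ and $y\in M_2$ be general. If their tangents were coplanar, the projection from the tangent at $x$ would have zero differential on $M_2$, and $M_2$ would be a plane curve. Suppose that the line $xy$ meets $M$ at a third point $z$. As $\dim M=1$, this line moves in a one parameter family of such lines through $z$. The tangent plane of the resulting cone along $xy$ contains the tangents at $x$ and $y$, a contradiction. Finally $\Xi$ determines finitely many planes through the tangent at $x$, and each meets $M_2$ in a finite set. The same holds with $x$ and $y$ exchanged.
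\end{proof}

\section{Two classical constructions}

\subsection{The cubo-cubic transformation}\label{subsec:cubo}

Let $\delta$ be a general cubo-cubic transformation (\cite[\S 7.2.2]{CAG}). It lifts to an isomorphism $\PP_3(C)\simeq\PP_3(C')$, where $C$ and $C'$ are smooth irreducible sextics, not contained in a plane. The fibres over $C'$ are the trisecant lines of $C$, which sweep out a surface of degree $8$, and symmetrically. Both $\delta$ and $\delta^{-1}$ are given by the maximal minors of a $4\times3$ matrix of linear forms.

Let $L$ be a line that meets $C'$ in $k\leq2$ points and is not tangent to it. On $L$ the matrix of $\delta^{-1}$ gives an injection $\OO_L(-1)^3\to\OO_L^4$, whose cokernel modulo torsion is $\OO_L(3-k)$. Since $\mathrm H^1(\OO_L(-1))=0$, the restriction of $\delta^{-1}$ to $L$ is given by the complete linear system. So it is an isomorphism onto a rational normal curve of degree $3-k$.

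\begin{definition}
A configuration $(F,\Theta,\Sf)$ in $\PP_3(\Gamma)\xrightarrow{\pi}\PP_3$ is \df{prepared} if
\begin{itemize}
\item no irreducible curve in $\Gamma\cup\pi(F)$ lies in a plane;
\item the lines that join two points of $\Gamma$, and whose strict transform meets twice a fibre of a member of $\Sf$, form a family of dimension at most $1$.
\end{itemize}
\end{definition}

\begin{pro}\label{pro:prep}
Let $\cf$ be a configuration in $Y=\PP_3(\Gamma)$, and let $C$ be a general translate of the sextic above. Then $C$ is admissible, $Y(C)\simeq\PP_3(C'\cup\Gamma)$, and $\cf^C$ is prepared. Each of \textup{(P1)} and \textup{(P2)} is preserved.
\end{pro}

\begin{proof}
By Lemmas~\ref{lem:kleiman} and~\ref{lem:down} we only have to show that $\cf^C$ is prepared. An irreducible curve of $\Gamma\cup\pi(F)$ is transverse to the octic surface of trisecants. So its image meets $C'$ in at least $8$ distinct points and does not lie in a plane.

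By Lemma~\ref{lem:chords} it is enough to consider the lines $L$ that meet $C'\cup\Gamma$ in exactly two points, both smooth, without tangency. Let $k$ of these points be on $C'$. The curve $\gamma=\delta^{-1}(L)$ is a rational normal curve of degree $3-k$ through $2-k$ points of $\Gamma$. It belongs to a general translate of a fixed family of dimension $4-k$. The fibres over $C$ are lines in the target of $\delta$, so $L$ meets each of them at most once. It remains to treat a member $S$ of the original collection.

\smallskip
\begin{itemize}
\item Assume that $S$ is not exceptional for $\pi$. We may suppose $S^\circ\cap\Exc(\pi)=\emptyset$. If $\gamma$ meets a fibre of $S$ twice, we get $4-k$ distinct points on $\gamma$. They are linearly independent, and such tuples form an orbit of dimension $3(4-k)$. The tuples made of $2-k$ points of $\Gamma$ and two points of a fibre have dimension at most $5-k$. The tuples on a curve of the family have dimension at most $2(4-k)$. The intersection has dimension at most $(5-k)+2(4-k)-3(4-k)=1$.

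\smallskip
\item Assume that $S$ is exceptional. We may suppose that $S^\circ$ lies over the smooth locus of $\Gamma$. If a fibre is met twice, then $k=0$, and the two points of $S$ are the normal directions of the twisted cubic $\gamma$ at its two points on $\Gamma$. Pairs of skew lines with a point on each form an orbit of dimension $10$. Those that give two points on a fibre of $S$ have dimension at most $3+2$. Those tangent to a curve of the family have dimension at most $4+2$. The intersection again has dimension at most $1$.
\end{itemize}
\smallskip
In both cases the tuple determines $L$.
\end{proof}

\subsection{The secants of a twisted cubic}

Let $T$ be a twisted cubic and $R=\PP_3(T)$. The quadrics through $T$ define a $\PP_1$-bundle $\tau\colon R\to\PP_2$, whose fibres are the secant and tangent lines of $T$. Let $E\subset R$ be the exceptional divisor. It is a double cover of $\PP_2$, and $\tau$ maps each fibre of $E\to T$ isomorphically onto a line. We use $R$ to pass from any $\PP_1$-bundle over $\PP_2$ to $\PP_3$.

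\begin{pro}\label{pro:return}
Let $\rho\colon V\to\PP_2$ be a $\PP_1$-bundle, and let $\cf=(G,\Xi,\Sf)$ be a configuration in $V$. There is a chart $V(K)\simeq\PP_3(T\cup K')$, with $K$ admissible, such that $\cf^K$ has properties \textup{(P1)} and \textup{(P2)} over $\PP_3$. This chart is adapted to $\cf$ under the hypothesis
\begin{itemize}
\item[$(*)$] outside finitely many fibres, $\rho$ is injective on $G$ and the direction of the fibres of $\rho$ is not in $\Xi$.
\end{itemize}
\end{pro}

\begin{proof}
Write $V$ and $R$ as the bundles of lines in vector bundles $\mathscr V$ and $\mathscr E$ of rank $2$. Fix $k$ such that $\mathscr V^\vee\otimes g^*\mathscr E(k-1)$ is globally generated for all $g\in\PGL_3$. A section $h$ of $\mathscr V^\vee\otimes g^*\mathscr E(k)$ can then have arbitrary values at two points, or an arbitrary $1$-jet at one point. For $k$ large the pairs $(g,h)$ form a vector bundle over $\PGL_3$. Take a general pair, and let $\gamma\colon V\dto R$ be the map that it defines.

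By Bertini's theorem $h$ vanishes nowhere and $\Delta=\{\det h=0\}$ is a smooth curve. It avoids any given finite set and is transversal to $\rho(G)$. Over $\Delta$, the kernel and the image of $h$ define smooth curves $K\subset V$ and $K'\subset R$, and $\gamma$ lifts to an isomorphism $V(K)\simeq R(K')$. The fibres over $K'$ are the strict transforms of the fibres of $\rho$ over $\Delta$.

Fix $x\in V$, $y\in R$, $b\in\PP_2$. Each of the following conditions defines an irreducible set of pairs $(g,h)$.
\begin{itemize}
\item[(a)] $x\in K$. The codimension is $2$, and the tangent to $K$ at $x$ can be any non vertical direction.
\item[(b)] $\rho(x)\notin\Delta$ and $\gamma(x)=y$. The codimension is $3$, and $d\gamma_x$ can be any isomorphism that respects the vertical directions.
\item[(c)] $b\in\Delta$ and $y$ is the corresponding point of $K'$. The codimension is $4$, and the tangent to $K'$ at $y$ can be any non vertical direction.
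\end{itemize}
Two such conditions are independent when they concern distinct fibres of $\rho$ and, for (b) and (c), distinct fibres of $\tau$. In each count below, the first number bounds the dimension of the possible positions and the second is the codimension of the condition.

By (a), the curve $K$ misses $G$ and $S\setminus S^\circ$ for $S\in\Sf$ ($1<2$). It is not tangent to $S^\circ$ ($2<3$) and meets no fibre of $S$ twice ($3<4$). So $K$ is admissible. With respect to $\sigma\colon R(K')\to R$, which has no special curve, $\cf^K$ has properties (P1) and (P2). Under $(*)$ it has property (P3), by the choice of $\Delta$. By Lemma~\ref{lem:down}, applied to the chart $R=\PP_3(T)$, it remains to show that the marked set $G'=K'\cup\sigma(G)$ of $\sigma(\cf^K)$ is transverse to $E$.

\smallskip
\begin{itemize}
\item The image of any given finite subset of $G$ misses $E$ ($2<3$). We apply this to $G\setminus G^\circ$, to the points over which $\Xi$ is infinite, and to the ramification points of $\rho$ on the non vertical components. The points of $K'$ over $\Delta\cap\rho(G)$ also miss $E$ ($1+2<4$). So $G'$ meets $E$ only at smooth points. Each of them is either of type (b) with $x\in G^\circ$, or of type (c) and unmarked.

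\smallskip
\item In type (b), the pair $(x,y)\in G\times E$ moves in dimension $3$. For $x$ on a non vertical component, tangency to $E$ is one more condition ($3<4$). A vertical component goes to a general fibre of $\tau$, which is transversal to $E$. In both cases it is one more condition that the fibre of $E$, which is not vertical, has a marked direction ($3<4$). In type (c), the pair $(b,y)$ moves in dimension $4$, and tangency is one more condition ($4<5$).

\smallskip
\item Two distinct points on a fibre of $E$ lie on distinct fibres of $\tau$, and such pairs move in dimension $3$. According to the types of the two points, the counts are $3+1+1<6$, $3+1+2<7$ and $3+2+2<8$. So $G'$ meets no fibre of $E$ twice.\qedhere
\end{itemize}
\end{proof}

\section{The elementary transformation along a nodal curve}\label{sec:elem}

\subsection{Construction}

The following construction turns all the exceptional divisors over $\Gamma$ into non exceptional ones at once.

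\begin{lem}\label{lem:elem}
Let $\rho\colon V\to\PP_2$ be a $\PP_1$-bundle and $\Gamma\subset V$ a nodal curve. Assume that $\rho_{|\Gamma}$ is locally an embedding, that $D=\rho(\Gamma)$ has only nodes, and that $\rho_{|\Gamma}$ is injective except over some nodes $b_1,\dots,b_s$ of $D$. Then there are a $\PP_1$-bundle $V^+\to\PP_2$, a nodal curve $\Gamma^+\subset V^+$ isomorphic to $\Gamma$ over $D$, and a birational map $V(\Gamma)\dto V^+(\Gamma^+)$ over $\PP_2$ with the following properties. Here $\pi$, $\pi^+$ are the projections to $V$, $V^+$, and $\ell$, $\ell^+$ are the unions of the strict transforms of the fibres over the $b_j$.
\begin{enumerate}
\item The map is an isomorphism between the complements of $\ell$ and $\ell^+$, and it lifts to $V(\Gamma)(\ell)\simeq V^+(\Gamma^+)(\ell^+)$.
\item The curve $\ell^+$ is transverse to the exceptional divisors of $\pi^+$. The morphisms $\pi$ and $\pi^+$ have the same special curves.
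\item Over a point of $D$ other than the $b_j$, the morphism $\pi^+$ contracts exactly the strict transform of the fibre of $\rho$ and, if there is one, the special curve. Over $b_j$ it contracts exactly the strict transforms of the two exceptional fibres of $\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\mathscr F=\rho_*(\II_\Gamma\otimes\OO_V(1))$. The computations below show that $\mathscr F$ is locally free of rank $2$. Let $V^+=\mathrm{Proj}(\mathrm{Sym}\,\mathscr F)$. Let $\Gamma^+$ be the curve onto which $V\dto V^+$ contracts $\rho^{-1}(D)$, with its components in the \emph{reverse} order. The statement is local over $\PP_2$ for the analytic topology. We use coordinates $(u,v)$ on the base and $z=z_1/z_0$ on the fibre.

\smallskip
\begin{itemize}
\item At a smooth point of $D$ we may take $\Gamma=\{z=u=0\}$. Then $\mathscr F$ has basis $z_1$, $uz_0$, and $w=u/z$ is a fibre coordinate on $V^+$. We get $\Gamma^+=\{w=u=0\}$, and both blow ups are the closure of $\{zw=u\}$.

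\smallskip
\item At the image of a point of $C_i\cap C_j$, $i<j$, we may take $C_i=\{z=u=0\}$ and $C_j=\{z=v=0\}$. Then $\mathscr F$ has basis $z_1$, $uvz_0$. Put $w=uv/z$, so that $\Gamma^+=\{w=uv=0\}$. The threefold $V(\Gamma)$ is embedded over the base by the three functions $z$, $z/u$, $z/uv$. Because the order is reversed, $V^+(\Gamma^+)$ is embedded by $w$, $w/v$, $w/uv$. These are the inverses of the previous three functions, so the two threefolds are equal. The central fibre is a chain of three curves, and the middle one is special for both $\pi$ and $\pi^+$.

\smallskip
\item At $b_j$ we may take the two branches to be $\{z=0,\,u=0\}$ and $\{z=\infty,\,v=0\}$. Then $\mathscr F$ has basis $vz_1$, $uz_0$. Put $w=vz/u$. The branches of $\Gamma^+$ are $\{w=\infty,\,u=0\}$ and $\{w=0,\,v=0\}$. Both blow ups are graphs of the pair of functions $a=u/z=v/w$ and $b=vz=uw$. So they are the two small resolutions of the ordinary double point $ab=uv$, with exceptional curves $\ell$ and $\ell^+$. Blowing up either curve gives the blow up of this double point.
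\end{itemize}
\smallskip
Properties (2) and (3) are read from these equations.
\end{proof}

\subsection{Choice of the projection}

\begin{pro}\label{pro:move}
Let $\cf$ be a configuration with property \textup{(P1)} in $Y=\PP_3(\Gamma)$. There are a $\PP_1$-bundle $V^+$ over $\PP_2$, a nodal curve $\Gamma^+\subset V^+$, and a configuration $\cf^+$ in $V^+(\Gamma^+)\xrightarrow{\pi^+}V^+$ such that
\begin{enumerate}
\item if $\cf^+$ has an adapted chart, so has $\cf$;
\item $\cf^+$ has properties \textup{(P1)} and \textup{(P2)};
\item if $\cf$ also has property \textup{(P2)}, then $\cf^+$ has property \textup{(P3)} and $\pi^+(\cf^+)$ satisfies~$(*)$.
\end{enumerate}
\end{pro}

\begin{proof}
By Proposition~\ref{pro:prep} and Lemma~\ref{lem:up} we may assume that $\cf=(F,\Theta,\Sf)$ is prepared. Let $\pi\colon Y\to\PP_3$ be the projection and $(M,\Xi)$ the marked set of $\pi(\cf)$. Let $\Sigma$ be the finite set made of $M\setminus M^\circ$ and of the points that are images of irreducible components of $F$. A \emph{chord} of a set will be a line that meets it in at least two points.

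\smallskip
\emph{Lines to be avoided.} In the Grassmannian $\GG$ of lines, the following hold outside a closed subset $\mathscr B$ of dimension at most $1$.
\begin{itemize}
\item[(a)] The line is not tangent to $M^\circ$ or to a component of $\Gamma$. If it passes through a node of $\Gamma$, it is not in the tangent plane there.
\item[(b)] If it is a chord of $M$, it meets $M$ in exactly two points, outside $\Sigma$, with non coplanar tangents and with directions outside $\Xi$.
\item[(c)] If it is a chord of $\Gamma$, its strict transform is transverse to each $S\in\Sf$.
\item[(d)] When (P2) holds, its strict transform misses $F\cap\Exc(\pi)$.
\end{itemize}
Indeed (a) is clear and (b) is Lemma~\ref{lem:chords}. For (d), the lines whose strict transform contains a given point of $\Exc(\pi)$, not on a special curve, lie in a pencil.

Let us check (c). Lemma~\ref{lem:chords}, applied to the marked sets of Notation~\ref{nota:down}, shows that the strict transform of a general chord of $\Gamma$ misses any given closed subset of $Y$ of dimension at most $1$. In particular it misses $S\setminus S^\circ$, and also $S\cap\Exc(\pi)$ if $S$ is not exceptional. It is transversal to the exceptional divisors by (a). On a chord with non coplanar tangents, the evaluation map of the family of chords is \'etale away from the two points on $\Gamma$. So by generic smoothness a general chord is transversal to a non exceptional $S$. Finally it meets no fibre twice because $\cf$ is prepared.

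\smallskip
\emph{The twisted cubic.} Let $T$ be a general translate of a twisted cubic, and let $B\simeq\PP_2\subset\GG$ be the surface of its secant and tangent lines. By Kleiman's theorem $T$ misses $M$, and $B$ misses $\mathscr B$. Moreover $B$ meets the surface of chords of $M$ transversally in finitely many points, none of which is a tangent of $T$. It also contains only finitely many lines that have a direction in $\Xi$, since such lines form a family of dimension at most $2$.

Let $\ell=\ell_1\cup\dots\cup\ell_s\subset Y$ be the union of the strict transforms of the chords of $\Gamma$ that belong to $B$. We claim that $T\cup\ell$ is a nodal curve admissible for $\cf$. It misses $F$ by (b). Each component is transverse to the members of $\Sf$, by (c) and Lemma~\ref{lem:kleiman}. It remains to compare two components.
\begin{itemize}
\item Consider pairs of distinct chords of $\Gamma$, outside $\mathscr B$, that meet each other or meet the same fibre of some $S$. Once the first chord is fixed, a general second chord does neither. So these pairs form a family of dimension at most $3$. Skew pairs of lines form an orbit of dimension $8$, in which $B\times B$ has dimension $4$. Concurrent pairs form an orbit of dimension $7$, in which $B\times B$ has dimension $3$. As $3+4<8$ and $3+3<7$, no such pair lies in $B\times B$.
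\item Let $S$ be non exceptional. Consider pairs $(L,t)$, where $L\notin\mathscr B$ is a chord of $\Gamma$ and $t\in\PP_3$ lies on a fibre of $S$ met by $L$. Those with $t\notin L$ have dimension at most $3$ in an orbit of dimension $7$, in which $B\times T$ has dimension $3$. Those with $t\in L$ have dimension at most $2$ in an orbit of dimension $5$, in which $B\times T$ has dimension $2$. So no such pair lies in $B\times T$. Hence $T$ and $\ell$ meet different fibres of $S$, and $T\cap\ell$ misses $S$.
\end{itemize}
This proves the claim.

\smallskip
\emph{The transformation.} Let $\rho\colon V=\PP_3(T)\to B$, so that $Y(T)=V(\Gamma)$. Near a chord of $M$ in $B$, the lines meeting either of the two branches form two smooth transversal hypersurfaces of $\GG$, and $B$ is transversal to their intersection. So $\rho$ maps the two branches to transversal curves. Together with (a) and (b), this shows that Lemma~\ref{lem:elem} applies. It gives
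\[
Y(T\cup\ell)\simeq V^+(\Gamma^+)(\ell^+)\longrightarrow V^+(\Gamma^+).
\]
Let $\cf^+$ be the image of $\cf^{T\cup\ell}$ by this morphism. Its marked set is $(F\cup\ell^+,\Theta)$. Since $F$ misses the exceptional divisors over $\ell^+$, assertion (1) follows from Lemmas~\ref{lem:down} and~\ref{lem:up}.

Property (P1) for $\cf^+$ follows from Lemma~\ref{lem:elem}(2). For (P2) we use the list of Lemma~\ref{lem:elem}(3). Suppose that a line of $B$ meets $\Gamma$ and that its strict transform meets $F$. Then it is a chord of $M$, or it has a direction in $\Xi$, or it meets $\Sigma$. There are finitely many such lines, and none lies in $M$. The exceptional fibres of $\pi$ over the $b_j$ are not contained in $F$, because they do not lie over $\Sigma$. So $F\cap\Exc(\pi^+)$ is finite, which proves (2).

Assume now that $\cf$ has property (P2). The points of $F\cap\Exc(\pi)$ lie over $\Sigma$. By (b), (d) and (P1) they are not in $\Exc(\pi^+)$. So a point of $F\cap\Exc(\pi^+)$ is outside $\Exc(\pi)$ and lies on a chord of $M$ that joins it to $\Gamma$. By (b) it lies over a smooth point of $\rho(\Gamma)$, it is the only point of $F$ on this chord, and the direction of the chord is not in $\Theta$. The intersection is transversal because the images of the two branches are. With Lemma~\ref{lem:elem}(2) this gives (P3). Finally $(*)$ holds because $B$ contains only finitely many chords of $M$ and finitely many lines with a direction in $\Xi$.
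\end{proof}

\subsection{The moving lemma}

\begin{pro}\label{pro:P1}
Every configuration with property \textup{(P1)} in $\PP_3(\Gamma)$ has an adapted chart.
\end{pro}

\begin{proof}
\emph{First assume that $\cf$ also has property} (P2). By Propositions~\ref{pro:move}(3) and~\ref{pro:return}, the configuration $\pi^+(\cf^+)$ has an adapted chart. So has $\cf^+$ by Lemma~\ref{lem:down}, and so has $\cf$.

\emph{Next, every $\PP_1$-bundle $V$ over $\PP_2$ is mobile.} Indeed, for a configuration $\cf$ in $V$, Proposition~\ref{pro:return} gives a configuration $\cf^K$ with properties (P1) and (P2) over $\PP_3$. The first step and Lemma~\ref{lem:up} apply.

\emph{Finally assume only} (P1). The configuration $\cf^+$ has properties (P1) and (P2) over $V^+$, and $V^+$ is mobile. By Lemma~\ref{lem:down} there is an admissible curve $\Lambda$ such that $(\cf^+)^\Lambda$ has properties (P1) and (P2) over $\PP_3$. We conclude by the first step, Lemma~\ref{lem:up} and Proposition~\ref{pro:move}(1).
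\end{proof}

\begin{cor}\label{cor:mobile}
The blow up of a mobile threefold along a point or a smooth irreducible curve is mobile. Hence every threefold obtained from $\PP_3$ by successive blow ups with smooth centres is mobile.
\end{cor}

\begin{proof}
Let $Z$ be mobile and let $W\subset Z$ be a smooth irreducible curve. The morphism $Z(W)\to Z$ has no special curve, so any configuration $\cf$ in $Z(W)$ has property (P1). By Lemma~\ref{lem:down} there is an admissible curve $\Lambda$ such that $Z(W)(\Lambda)\simeq\PP_3(\Gamma_0\cup W)$ and $\cf^\Lambda$ has property (P1). Proposition~\ref{pro:P1} and Lemma~\ref{lem:up} give an adapted chart.

Now let $Z_p$ be the blow up of a point $p$, with exceptional divisor $E_p$, and let $\cf$ be a configuration in $Z_p$. Choose $H$ on $Z$ such that $H-E_p$ is very ample. Let $L$ be the intersection of two general members of $|H-E_p|$. It is smooth and irreducible. It is admissible for $\cf$, by the same counts as for $K$ in Proposition~\ref{pro:return}. Since $L\cdot E_p=1$, it maps isomorphically to a curve of $Z$ through $p$. Let $f$ be the fibre of $Z(L)$ over $p$. Then
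\begin{equation}\label{eq:point}
Z_p(L)\simeq Z(L)(f),
\end{equation}
because both sides are the blow up of the ideal $\II_p\cdot\II_L$. This threefold is mobile by the first case, and Lemma~\ref{lem:up} applies.
\end{proof}

\section{On the generators of $\Bir(\PP_3)$}

\subsection{Proof of Theorem~\ref{thm:dom}}

By \cite{Hironaka} there is a birational morphism $Z\to X$, where $Z$ is obtained from $\PP_3$ by successive blow ups with smooth centres. By Corollary~\ref{cor:mobile} the threefold $Z$ has a chart. This gives $\PP_3(\Gamma)\simeq Z(\Lambda)\to X$.

Now blow up the set of nodes of $\Gamma$. Then blow up the strict transform of $\Gamma$, which is smooth. Finally blow up the strict transforms of the lines that join the two tangent directions of $\Gamma$ in the exceptional planes. We claim that the result dominates $\PP_3(\Gamma)$. We must check that, near a node, the ideals $(z,u)$ and $(z,uv)$ become invertible. The first one is invertible after two steps. After one step the second one is invertible in the chart where $z$ is an equation of the exceptional plane. In the chart $v=uv'$, $z=uz'$ it is $u\cdot(z',uv')$. Blowing up $\{z'=v'=0\}$ makes it invertible, except in the chart $z'=v'z''$, where it becomes $uv'\cdot(z'',u)$. Here $(z'',u)$ is the ideal of the third centre. The remaining chart is symmetric.

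For the last assertion, let $Y$ be the blow up of $\PP_3$ along a disjoint union of points $p_j$ and smooth curves $C_i$. Let
\[
D=dH-\sum m_iE_{C_i}-\sum n_jE_{p_j},\qquad d>0,
\]
be the class of a fibre of a surjective morphism $Y\to\PP_1$. From $D^2=0$ we get
\[
0=D^2\cdot E_{p_j}=n_j^2,\qquad 0=D^2\cdot E_{C_i}=m_i\,(2d\deg C_i-m_i\deg N_{C_i}).
\]
So each ratio $m_i/d$ takes at most two values. Hence $Y$ has only finitely many morphisms onto $\PP_1$ with connected fibres, up to automorphisms of $\PP_1$. On the other hand the blow up $S$ of the plane at nine very general points has infinitely many conic bundle structures. So there is no birational morphism from $Y$ to $S\times\PP_1$.\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:gen}}

We use the strong factorization theorem.

\begin{thm}[{\cite[Th.~3]{Oda}}]\label{thm:strong}
Let $\phi\colon X\dto X'$ be a birational map between smooth projective complex threefolds. There are morphisms $\sigma\colon Z\to X$ and $\sigma'\colon Z\to X'$, each a composition of blow ups with smooth centres, such that $\phi=\sigma'\circ\sigma^{-1}$.
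\end{thm}

Let $\mathcal G\subset\Bir(\PP_3)$ be the subgroup generated by the nodal transformations. Let $Z$ be mobile. By Lemma~\ref{lem:two}, any two charts of $Z$ differ by a product of two nodal transformations. So all the charts of $Z$ lie in one orbit $[Z]$ of $\mathcal G$, acting by composition on the birational maps $Z\dto\PP_3$.

Let $W\subset Z$ be a smooth irreducible curve. A chart $Z(\Lambda)\simeq\PP_3(\Gamma)$ adapted to $(W,\emptyset,\emptyset)$ gives a chart $Z(W)(\Lambda)\simeq\PP_3(\Gamma\cup W)$ with the same underlying birational map. Hence $[Z(W)]=[Z]$. By \eqref{eq:point} we also have $[Z_p]=[Z]$ for every point $p$. All the threefolds involved are mobile by Corollary~\ref{cor:mobile}.

The identity is a chart of $\PP_3$. So any composition $\sigma\colon Z\to\PP_3$ of blow ups with smooth centres belongs to $[Z]$. For $\phi\in\Bir(\PP_3)$ take $\sigma$ and $\sigma'$ as in Theorem~\ref{thm:strong}. Both belong to $[Z]$, so $\phi\in\mathcal G$. Thus $\mathcal G=\Bir(\PP_3)$.

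\smallskip
If $\alpha$ and $\beta$ are nodal and $A\in\PGL_4$ is general, then $\alpha\circ A\circ\beta$ is nodal by Lemmas~\ref{lem:kleiman} and~\ref{lem:two}. The inverse of a nodal map is nodal, so any $\phi$ is a product $\alpha_m\circ\dots\circ\alpha_1$ of nodal maps. The algebraic family
\[
(A_1,\dots,A_{m-1})\longmapsto\alpha_m\circ A_{m-1}\circ\dots\circ\alpha_2\circ A_1\circ\alpha_1
\]
contains $\phi$, and its members are nodal for a dense set of parameters. Algebraic families are continuous by definition of the Zariski topology (\emph{see} \cite{BF}). So $\phi$ is in the closure of the set of nodal transformations.

\smallskip
Finally let $\alpha$ be nodal, let $\delta$ be as in \S\ref{subsec:cubo}, and let $A$ be general. The nodal map $\delta\circ A\circ\alpha$ is given by the maximal minors of the matrix obtained by substituting the components of $A\circ\alpha$ in the matrix of $\delta$. These minors have no common factor, because the sextic $C$ misses the images of the surfaces contracted by $A\circ\alpha$. By the Hilbert--Burch theorem the base scheme of $\delta\circ A\circ\alpha$ is ACM. So is that of $\delta\circ A$, and $\alpha=(\delta\circ A)^{-1}\circ(\delta\circ A\circ\alpha)$.\hfill$\square$

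\section{Higher dimension}

\subsection{Proof of Theorem~\ref{thm:high}}

For a smooth birational model $P$ of $X$ and a divisorial valuation $v$ with a centre on $P$, let $a(v,P)$ be the discrepancy. If $v$ is exceptional over $P$, then $a(v,P)\geq1$. Equality holds exactly when $v$ is the multiplicity along a subvariety of codimension $2$ (\emph{see} \cite[Lemmas 2.29 and 2.45]{KM}). Set
\[
e(P)=\sum\big(a(v,P)-1\big),
\]
where $v$ runs over the finite set $\mathcal V$ of prime divisors of $X$ that are exceptional over $P$.

\begin{pro}\label{pro:e}
There is a model $P\simeq\PP_n$ of $X$ with $e(P)=0$.
\end{pro}

\begin{proof}
Let $P\simeq\PP_n$ be a model with $e(P)>0$. We construct another one with smaller $e$.

Choose $c$ minimal for inclusion among the centres of the $v\in\mathcal V$ with $a(v,P)\geq2$. No centre of an element of $\mathcal V$ is strictly contained in $c$, since those of discrepancy $1$ have codimension $2$. If $c$ has codimension $2$, put $W=c$. Otherwise let $W$ be the intersection of two general hypersurfaces of large degree through $c$. In both cases $W$ is reduced of pure codimension $2$, is smooth at some point $x\in c$, and contains no centre other than $c$.

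Let $o\in P$ be a general point, let $V$ be its blow up, and let $\rho\colon V\to\PP_{n-1}$ be the projection from $o$. The line $ox$ meets $W$ only at $x$ and is not tangent to it. So $W$ maps isomorphically onto the hypersurface $D=\rho(W)$ over an open set $U\ni\rho(x)$ whose complement has codimension at least $2$ and lies in $D$. The cone $\rho^{-1}(D)$ contains no centre other than $c$.

Let $f$ be an equation of this cone at $x$. We claim that $v(f)=v(\II_W)$ for every $v\in\mathcal V$ with centre $c$. Indeed the cone is smooth at $x$, and its tangent hyperplane is spanned by $T_xW$ and $o$. The equations of two such cones with distinct tangent hyperplanes generate $\II_W$ at $x$. So the vertices $o$ with $v(f)>v(\II_W)$ lie in one hyperplane.

Locally over $U$, near $D$, we have $W=\{z=f=0\}$, where $z$ is a fibre coordinate and $f$ is an equation of $D$. Let $V^+\to U$ be the elementary transform along $W$, which is the $\PP_1$-bundle with fibre coordinate $z/f$. If $v\in\mathcal V$ has centre $c$, then $v(z/f)\geq0$, so
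\[
a(v,V^+)=a(v,P)-v(f)<a(v,P).
\]
The other elements of $\mathcal V$ keep their discrepancies. The only divisors of $P$ contracted in $V^+$ are the components of the cone, and they have discrepancy $1$. Hence $e(V^+)<e(P)$.

It remains to return to $\PP_n$, as in Proposition~\ref{pro:return}. Let $R\subset\PP_n\times\PP_{n-1}$ be the smooth intersection of $n-1$ general divisors of bidegree $(1,1)$. It is a $\PP_1$-bundle over the complement of a subset of codimension at least $2$ of $\PP_{n-1}$. The morphism $R\to\PP_n$ is birational. Its fibres of dimension $r$ lie over the locus where a general $(n-1)\times n$ matrix of linear forms has corank $r$, which is empty or smooth of codimension $r(r+1)$. So its exceptional divisors come from $r=1$, where it is the blow up of this locus, and they have discrepancy $1$.

Identify the two bases by a general automorphism of $\PP_{n-1}$. Over the open set where both $V^+$ and $R$ are $\PP_1$-bundles, define $V^+\dto R$ by a general homomorphism $h$ between the corresponding vector bundles, after a large twist. The divisor $\Delta=\{\det h=0\}$ is reduced, and any given point of $V^+$ is sent to a general point of $R$. So $V^+\dto\PP_n$ is a local isomorphism at the generic points of the centres of the divisors of $X$ that are exceptional over $V^+$. The divisors contracted by $V^+\dto R$ lie over $\Delta$ and have discrepancy $1$. Their centres have dimension $n-2$ and are not contained in $\Exc(R\to\PP_n)$, because it imposes two conditions on $h$ that its image be a given point of $R$. So the new model $P'\simeq\PP_n$ satisfies $e(P')=e(V^+)<e(P)$.
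\end{proof}

Take $P$ as in Proposition~\ref{pro:e}. Every prime divisor of $X$ is either a hypersurface of $P$ or the multiplicity along one of finitely many subvarieties $Z_j$ of codimension $2$. Let $|A|$ be a complete base point free linear system on $X$. Let $s$ be a general section of $\OO_X(A)$, and let $\Phi$ be the equation of the corresponding member of the strict transform of $|A|$ on $P$. Put $d=\deg\Phi$ and $m_j=\mathrm{mult}_{Z_j}\Phi$. Every member of this strict transform has multiplicity at least $m_j$ along $Z_j$. Conversely let $\Psi$ be a form of degree $d$ with at least these multiplicities. Then $(\Psi/\Phi)\,s$ has no pole along a prime divisor of $X$ of either kind. As $X$ is normal, it is a section of $\OO_X(A)$. This proves the first assertion.

For the second one, let $X$ be the normalized graph of $\phi\in\Bir(\PP_n)$. Let $\beta$ and $\alpha$ be the compositions of $P\dto X$ with the two projections. These projections are given by complete linear systems, and $\phi=\alpha\circ\beta^{-1}$.\hfill$\square$

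\begin{rem}
The literal analogue of Theorem~\ref{thm:dom} is false for $n\geq5$. By \cite{Barth}, smooth subvarieties of codimension $2$ of $\PP_n$ then have $b_1=0$. So successive blow ups of $\PP_n$ along smooth strict transforms of such subvarieties have $b_3=0$. They cannot dominate the blow up of $\PP_n$ along a curve of positive genus.
\end{rem}

\end{document}
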